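\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\numberwithin{equation}{section}

\begin{document}

\title[Factorization of Bundle Automorphisms of Any Rank]{Holomorphic Factorization of Vector Bundle Automorphisms of Any Rank and the Number of Factors}
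\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a holomorphic vector bundle of any rank $r\ge2$ over a Stein space of dimension $n$. We show that every null-homotopic holomorphic automorphism of $E$ of determinant one is a product of at most $C(1+n/r)$ unipotent holomorphic automorphisms, where $C$ is an absolute constant. Up to the value of $C$, this is optimal for all $n$ and $r$. For the trivial bundle, $8\lceil n/r\rceil+14$ unitriangular factors suffice.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a reduced Stein space of finite dimension $n$ and let $E\to X$ be a holomorphic vector bundle of rank $r\ge 2$. We write $\Aut(E)$ for the group of holomorphic automorphisms of $E$, and $\SAut(E)$ for the subgroup of \textit{special} ones, those of determinant $1$. An automorphism $u$ is \textit{unipotent} if $u(x)-\Id$ is nilpotent on every fibre $E_x$. An element of $\SAut(E)$ is \textit{null-homotopic} if it can be joined to $\Id$ through continuous special automorphisms.

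We prove two theorems about this setting.

\begin{Thm}\label{thm:main}
An automorphism $F\in\SAut(E)$ is a product
\[F=u_1\cdot u_2\cdots u_K\]
of unipotent holomorphic automorphisms if and only if it is null-homotopic. In that case one can take $K\le 3000\,(\lceil n/r\rceil+1)$.
\end{Thm}

Let $K(n,r)$ be the least number of factors which suffices for all $X$ of dimension $n$, all $E$ of rank $r$ and all null-homotopic $F$. Its order of magnitude is $1+n/r$, uniformly in both variables.

\begin{Thm}\label{thm:sharp}
For all $n\ge1$ and $r\ge2$,
\[1+\frac{n+1}{2(r-1)}\ \le\ K(n,r)\ \le\ 3000\left(\Big\lceil \frac nr\Big\rceil+1\right).\]
\end{Thm}

For trivial bundles the continuous factorization is due to Vaserstein \cite{Vas}. The holomorphic one was asked for by Gromov \cite{Gro} and established by Ivarsson and Kutzschebauch \cite{IKa}. Hultgren and Wold \cite{HW} treated continuous automorphisms of arbitrary bundles, and posed the holomorphic case as a problem \cite[\S1.4]{HW}. Ioni\c t\u a and Kutzschebauch \cite{IoK} solved that problem for $r=2$. They also showed that $K(n,2)$ is finite, by an indirect argument which gives no estimate. Theirs is the closest earlier work, and it is the holomorphic result for bundles recorded in the recent survey \cite{HK}. Theorem \ref{thm:main} solves the problem of Hultgren and Wold in every rank, and its bound is new also for $r=2$.

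We do not use the factorization theorems just quoted. In fact the method gives a new proof of the theorem of \cite{IKa}, with an explicit number of factors.

\begin{Thm}\label{thm:trivial}
Every null-homotopic holomorphic map $X\to\operatorname{SL}_r(\C)$ is a product of $8\lceil n/r\rceil+14$ holomorphic unitriangular matrices, alternately upper and lower.
\end{Thm}

Better values are known for $n\le2$ \cite{IKb,Bru}, and in the limit $r\to\infty$ with $n$ fixed \cite{DV}. For $n\ge3$ we know of no earlier explicit bound valid for all $r$. That the number of factors has to grow with the dimension was discovered by Phillips \cite{Ph} for products of exponentials of continuous matrices; see \cite{HK} for the unitriangular version.

Let us describe the proof. As in \cite{IKa} and \cite{IoK}, a continuous factorization is made holomorphic by an Oka principle. The main difference is that our factors are at first not unipotent, and not even special. They are \textit{pseudo-reflections} $\Id+v\otimes\lambda$, where $(v\otimes\lambda)(y)=\lambda(y)v$. In some factors the vector is prescribed, and in the others the covector. For this mixed product the factorizations form an elliptic submersion over $X$ with no singular set, in every rank (Subsection \ref{ss:oka}).

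The prescribed sections are chosen in Section \ref{s:frames}, and the factorization into pseudo-reflections is carried out in Section \ref{s:pseudo}. Its topological input is a null-homotopy of length $O(1+n/r)$ in the operator norm. This is a quantitative form, for unitary groups, of the uniform homotopies of Calder and Siegel \cite{CS} and of \cite{HW}. In Section \ref{s:unipotent} we trade about $r/2$ pseudo-reflections at a time for three unipotent factors and one pseudo-reflection. The determinants of the remaining pseudo-reflections are then cancelled along the edges of an expander graph, which keeps the count linear. Section \ref{s:number} contains the proofs of Theorems \ref{thm:sharp} and \ref{thm:trivial}, and a second upper bound which is better for small $n$.

The logarithm of a unipotent automorphism $u$ is a polynomial in $u-\Id$. So, as in \cite{DK} and \cite{IoK}, we get a statement on exponentials.

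\begin{Cor}
Every null-homotopic $F\in\SAut(E)$ is a product of at most $3000\,(\lceil n/r\rceil+1)$ exponentials of holomorphic trace zero endomorphisms of $E$.
\end{Cor}

\section{Preliminaries}\label{s:prelim}

Complex spaces are second countable. We put $R=\O(X)$, write $\Gamma(E)$ for the $R$-module of holomorphic sections, and write $g^T$ for the automorphism of $E^*$ dual to $g$. Throughout the paper
\[L=\lceil n/r\rceil+1,\qquad m=2L,\qquad N=4m,\qquad k=\lfloor r/2\rfloor+1 .\]
Note that $2\le k\le r$. We use two standard consequences of Cartan's theorems. First, the module of sections of a vector bundle on $X$ is finitely generated and spans every fibre. Second, a finitely generated ideal of $R$ without zeros equals $R$. We also use that $X$ can be triangulated as a locally finite simplicial complex of dimension $2n$ \cite{Gie}.

For $W=(v_1,\dots,v_p)\in\Gamma(E)^p$ consider the finitely generated ideal
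\[J(W)=\{\omega(v_1,\dots,v_p):\omega\in\Gamma(\Lambda^pE^*)\}\subset R.\]
Its zero set is the set where the $v_a$ are linearly dependent. It does not change if an automorphism is applied to all $v_a$, and $J(W)\subset J(W')$ for every subtuple $W'$. If $f=\omega(v_1,\dots,v_p)$, then leaving the $a$-th argument free gives $\mu_a\in\Gamma(E^*)$ with
\begin{equation}\label{eq:cramer}
\mu_a(v_b)=f\,\delta_{ab}.
\end{equation}

Let $\pi:Z\to X$ be a holomorphic submersion, that is, locally a projection $U\times V\to U$ with $U\subset X$ open and $V$ open in a Euclidean space. A \textit{dominating spray} is a holomorphic map $s:Z\times\C^d\to Z$ with $\pi(s(z,t))=\pi(z)$ and $s(z,0)=z$, whose $t$-derivative at $t=0$ maps onto the tangent space of the fibre at each $z$. We need only the following case of the Oka principle of Gromov \cite{Gro}, Forstneri\v c and Prezelj \cite{FP}, and Forstneri\v c \cite[Theorem 8.3]{For}.

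\begin{Thm}\label{thm:oka}
Let $Z\to X$ be a holomorphic submersion with a dominating spray, over a finite dimensional reduced Stein space. Then every continuous section is homotopic, through sections, to a holomorphic one. If the given section is holomorphic near a closed subvariety, the homotopy can be kept fixed on that subvariety.
\end{Thm}

Our second tool is the Bruhat decomposition of the loop group. Let $\cH=\C[z,z^{-1}]^r$ with the $L^2$ product of the unit circle. Let $e_0,\dots,e_{r-1}$ be the standard basis of $\C^r$, put $e_{j+r\nu}=z^\nu e_j$, and let $\cH_p$ be the span of the $e_q$ with $q\ge p$.

A \textit{lattice} is a subspace $W\subset\cH$ with $zW\subset W$ and $\cH_p\subset W\subset\cH_{-p}$ for large $p$. Its \textit{index} $\kappa$ is defined by $\dim\cH_p/W=\kappa-p$ whenever $W\subset\cH_p$. Its \textit{order set} is
\[\Sigma=\{p\in\Z:W\cap\cH_p\ne W\cap\cH_{p+1}\}.\]
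We have $\Sigma+r\subset\Sigma$. Whether $W\subset\cH_p$, or $\cH_p\subset W$, depends only on $\Sigma$.

Let $\Omega_\kappa$ be the space of continuous loops $\ell:S^1\to\mathrm U(r)$ with $\ell(1)=\Id$ and $\deg\det\ell=\kappa$. Let $\Omega_\kappa^{\rm pol}$ consist of the Laurent polynomial loops in $\Omega_\kappa$, with the direct limit topology. For the next theorem see \cite[Chapter 8]{PS}, and also \cite{GR,Mit}.

\begin{Thm}\label{thm:loops}
The inclusion $\Omega^{\rm pol}_\kappa\to\Omega_\kappa$ is a weak homotopy equivalence. The map $\ell\mapsto\ell\cH_0$ is a bijection of $\Omega^{\rm pol}_\kappa$ onto the set of lattices of index $\kappa$. The partition of the lattices by their order set $\Sigma$ is a CW decomposition of $\Omega^{\rm pol}_\kappa$ into cells $\C^{d(\Sigma)}$, where
\[d(\Sigma)=\#\{(p,q):p\in\Sigma,\ p-r\notin\Sigma,\ q\notin\Sigma,\ q>p\}.\]
\end{Thm}

The coordinates on a cell are the coefficients of the $r$ reduced generators $e_p+\sum_{q>p,\,q\notin\Sigma}c_{pq}e_q$ of $W$, where $p\in\Sigma$ and $p-r\notin\Sigma$.

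\section{Generic Sections. Construction of the Frames}\label{s:frames}

A \textit{frame} is a pair $(V,\Lambda)$, where $V$ is a list of $3k$ holomorphic sections of $E$ and $\Lambda$ is a list of $3k$ holomorphic sections of $E^*$. Each list is divided into three consecutive \textit{parts} of length $k$. The frame is \textit{regular} at $x$ if each of the six parts is linearly independent at $x$, $V$ spans $E_x$, and $\Lambda$ spans $E_x^*$.

\begin{Lem}\label{lem:generic}
There are frames $(V_i,\Lambda_i)$, $i=1,\dots,N$, such that at each point of $X$ fewer than $m$ of them fail to be regular.
\end{Lem}

\begin{proof}
A frame is a section of $(E\oplus E^*)^{3k}$. In each fibre of this bundle the non-regular values form an algebraic set of codimension
\[\min(r-k+1,\,3k-r+1)\ge r/2.\]
Choose a finite dimensional space $T$ of sections which spans every fibre, and fix $m$ of the $N$ indices. Consider the points $(x,\tau_1,\dots,\tau_N)$ of $X\times T^N$ such that the frames with these indices are all non-regular at $x$. They form an analytic set of dimension at most $n+N\dim T-mr/2$. Since $mr/2=Lr>n$, its projection to $T^N$ has measure zero. Choose a point of $T^N$ outside these finitely many projections.
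\end{proof}

We next connect the frames by a sparse graph which survives the failure of $m$ vertices. The argument is the usual probabilistic construction of expanders, going back to Pinsker \cite{Pin}.

\begin{Lem}\label{lem:graph}
There is a graph on $\{1,\dots,N\}$ with at most $8N$ edges such that, after deleting any set of at most $m$ vertices, some connected component has more than $2m$ vertices.
\end{Lem}

\begin{proof}
Choose $8N=32m$ ordered pairs of vertices independently and uniformly, and use them as edges, discarding loops. Two given disjoint sets of $m$ vertices are joined by no edge with probability $(7/8)^{32m}$. There are $(4m)!/(m!\,m!\,(2m)!)\le64^m$ such pairs of sets, and $64\,(7/8)^{32}<1$. So there is a graph in which any two disjoint sets of at least $m$ vertices are joined by an edge.

After the deletion at least $3m$ vertices remain. If every component had fewer than $m$ vertices, some union of components would have between $m$ and $2m$ vertices. It would then be joined to the other remaining vertices, which is absurd. So some component has at least $m$ vertices. Fewer than $m$ remaining vertices lie outside it, so it has more than $2m$.
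\end{proof}

We fix these frames and this graph. Call a set $S$ of vertices \textit{large} if it spans a connected subgraph and $|S|>2m=N/2$. Any two large sets meet.

Let $\fa_i\subset R$ be the product of the following eight ideals: the ideals $J(\cdot)$ of the six parts of $(V_i,\Lambda_i)$, the sum of the $J(W)$ over the subtuples $W$ of $V_i$ of length $r$, and the same sum for $\Lambda_i$. The zero set of $\fa_i$ is the set where the $i$-th frame is not regular. With $S$ running over the large sets, put
\[I_S=\prod_{i\in S}\fa_i^3,\qquad \fb_i=\sum_{S\ni i}I_S\ \subset\ \fa_i^3 .\]
All these ideals are finitely generated. Let $X_S$ and $X_i=\bigcup_{S\ni i}X_S$ be the complements of the zero sets of $I_S$ and $\fb_i$. By the two lemmas the $X_S$ cover $X$. Hence $\sum_SI_S=\sum_i\fb_i=R$.

\begin{Prop}\label{prop:frames}
\begin{enumerate}
\item There is a continuous partition of unity $\chi_1,\dots,\chi_N$ with $\operatorname{supp}\chi_i\subset X_i$ and $\chi_i\le 1/(4L)$.
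\item If $h_i\in\fb_i$ and $\sum_ih_i=0$, then there are $h_{ij}=-h_{ji}\in\fa_i^3\fa_j^3$, one for each edge $\{i,j\}$, such that $h_i=\sum_jh_{ij}$ for all $i$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Take a partition of unity $(\varphi_S)$ subordinate to $(X_S)$ and set $\chi_i=\sum_{S\ni i}\varphi_S/|S|$. Recall that $|S|>2m=4L$.

(2) Let $\epsilon_1,\dots,\epsilon_N$ be the basis of $R^N$. Let $\mathcal M$ be the sum of the submodules $\fa_i^3\fa_j^3(\epsilon_i-\epsilon_j)$ over all edges. We must show that $h=\sum h_i\epsilon_i$ lies in $\mathcal M$.

Following a path inside a large set $S$ shows that $I_S(\epsilon_i-\epsilon_j)\subset\mathcal M$ for $i,j\in S$. Two large sets $S$ and $T$ meet, so $I_SI_T(\epsilon_i-\epsilon_j)\subset\mathcal M$ for $i\in S$ and $j\in T$. Thus $\fb_iI_T(\epsilon_i-\epsilon_j)\subset\mathcal M$ for all $i$ and all $j\in T$. Since $h=\sum_ih_i(\epsilon_i-\epsilon_j)$ for any fixed $j$, we get $I_Th\subset\mathcal M$. Now sum over $T$.
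\end{proof}

Covers in which each point lies in many of the sets, as in (1), are a device from Ostrand's work \cite{Ost} on Kolmogorov's superposition theorem.

\section{Factorization into Pseudo-Reflections}\label{s:pseudo}

\begin{Def}
A \textit{block of type $i$} is an automorphism
\[q=(\Id+v_1\otimes\alpha_1)\cdots(\Id+v_k\otimes\alpha_k)\in\Aut(E)\]
together with a function $h\in\fb_i$, its \textit{logarithm}, such that $\det q=e^h$. Here $(v_1,\dots,v_k)$ is a part of $V_i$ and $\alpha_a\in\fb_i\Gamma(E^*)$. \textit{Dual blocks} are defined in the same way in $\Aut(E^*)$, using $\Lambda_i$.
\end{Def}

This section is devoted to the following result.

\begin{Thm}\label{thm:blocks}
Every null-homotopic $F\in\SAut(E)$ can be written as $F=PQ$, where $Q$ is a product of $12N$ blocks, twelve of each type, and $P^T$ is a product of $3N$ dual blocks, three of each type. The $15N$ logarithms add up to zero.
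\end{Thm}

\subsection{An Elliptic Submersion}\label{ss:oka}

Let $v_1,\dots,v_s\in\Gamma(E)$ span every fibre of $E$, and let $\lambda_1,\dots,\lambda_l\in\Gamma(E^*)$ span every fibre of $E^*$. Individual sections may have zeros. A \textit{factorization} of $F\in\SAut(E)$ along these lists is a choice of sections $w_j$ of $E$ and $\alpha_i$ of $E^*$ with
\begin{equation}\label{eq:fact}
F=p_l\cdots p_1\,q_1\cdots q_s,\qquad p_j=\Id+w_j\otimes\lambda_j,\quad q_i=\Id+v_i\otimes\alpha_i .
\end{equation}
All factors are then invertible. A \textit{system of logarithms} for \eqref{eq:fact} consists of a continuous logarithm of the determinant of each factor, subject to two conditions. Each logarithm vanishes wherever the prescribed section $\lambda_j$ or $v_i$ of its factor vanishes, and the sum of all of them is zero.

\begin{Prop}\label{prop:oka}
If $F$ has a continuous factorization \eqref{eq:fact}, then it has a holomorphic one. If the former has a system of logarithms, the latter can be chosen to have one as well.
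\end{Prop}

\begin{proof}
Let $Z\subset E^l\oplus(E^*)^s$ be the set of pointwise solutions of \eqref{eq:fact}, so that factorizations are the sections of $Z\to X$. At a point of $Z$ over $x$ put
\[P_j=p_j\cdots p_1,\quad Q_i=q_1\cdots q_i,\quad \tilde\lambda_j=\lambda_jP_{j-1},\quad\tilde v_i=Q_{i-1}v_i .\]
Since $\tilde v_i-v_i$ lies in the span of $v_1,\dots,v_{i-1}$, the $\tilde v_i$ span $E_x$. In the same way the $\tilde\lambda_j$ span $E_x^*$.

For a variation $(\dot w,\dot\alpha)$ with $x$ fixed, use the linear coordinates $\xi_j=P_j^{-1}\dot w_j$ and $\eta_i=\dot\alpha_iQ_i^{-1}$. The variation $\dot\Psi$ of the product $\Psi=P_lQ_s$ is given by
\begin{equation}\label{eq:diff}
P_l^{-1}\dot\Psi\,Q_s^{-1}=\sum_j\xi_j\otimes\tilde\lambda_j+\sum_i\tilde v_i\otimes\eta_i .
\end{equation}
This linear map is onto $\End(E_x)$. By the implicit function theorem with parameters, $Z\to X$ is a submersion whose vertical tangent space is the kernel of \eqref{eq:diff}.

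Fix $i$ and $j$, and let $M=P_{j-1}Q_{i-1}$ be the product of the factors between $p_j$ and $q_i$. For $t\in\C$ replace
\[p_j\ \text{ by }\ p_j\exp(t\,Mv_i\otimes\lambda_j),\qquad q_i\ \text{ by }\ \exp(-t\,v_i\otimes\lambda_jM)\,q_i ,\]
and keep the other factors. This does not change $p_jMq_i$. The new factors have the required form. Indeed, with $c=\lambda_j(Mv_i)$ and the entire function $\phi(c,t)=(e^{ct}-1)/c$, the replacement reads
\[w_j\mapsto w_j+\phi(c,t)\,p_jMv_i,\qquad\alpha_i\mapsto\alpha_i+\phi(c,-t)\,\lambda_jMq_i .\]
We obtain a holomorphic map $\Phi_{ij}:Z\times\C\to Z$ over $X$ which is the identity for $t=0$. Its $t$-derivative $\Theta_{ij}$ at $t=0$ has coordinates $\xi_j=\tilde v_i$ and $\eta_i=-\tilde\lambda_j$, all others being zero.

We claim that the $\Theta_{ij}$ span the kernel of \eqref{eq:diff}. Let $(\xi,\eta)$ lie in the kernel. As the $\tilde v_i$ span $E_x$, we may subtract a combination of the $\Theta_{ij}$ and assume $\xi=0$. Then $\sum_i\eta_i(y)\tilde v_i=0$ for all $y\in E_x$. As the $\tilde\lambda_j$ span $E_x^*$, there are $y_j\in E_x$ with $\sum_jy_j\otimes\tilde\lambda_j=\Id$. The vector $-\sum_{i,j}\eta_i(y_j)\Theta_{ij}$ has $\xi_j$-coordinate $-\sum_i\eta_i(y_j)\tilde v_i=0$ and $\eta_i$-coordinate $\sum_j\eta_i(y_j)\tilde\lambda_j=\eta_i$. This proves the claim.

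So the composition of all $\Phi_{ij}$, with independent times, is a dominating spray. Theorem \ref{thm:oka} deforms the continuous factorization to a holomorphic one. Logarithms continue uniquely along this homotopy. Their sum takes values in $2\pi i\Z$, and so does each logarithm at a zero of its prescribed section. By continuity in the homotopy parameter these values remain zero.
\end{proof}

The maps $\Phi_{ij}$ are similar in spirit to Goldman's twist flows \cite{Gol}. They exist because, for any $v$ and $\lambda$, the group $\exp(t\,v\otimes\lambda)$ consists of pseudo-reflections of both kinds.

\subsection{Short Null-Homotopies}

Fix a continuous Hermitian metric on $E$. An endomorphism $b$ is \textit{accretive} if $\operatorname{Re}\langle by,y\rangle>0$ for all $y\neq0$. Accretive endomorphisms form a convex set. Their spectra lie in the open right half plane, so the principal logarithm $\Log b$ is defined and continuous in $b$.

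\begin{Prop}\label{prop:short}
Let $u$ be a continuous section of $\mathrm{SU}(E)$ which is homotopic to $\Id$ through such sections. Then there is a homotopy $\gamma(t)$, $0\le t\le1$, of sections of $\mathrm{SU}(E)$ from $\Id$ to $u$ such that $\gamma(s)^{-1}\gamma(t)$ is accretive whenever $|s-t|\le1/(4L)$.
\end{Prop}

We first locate the cells of small dimension in Theorem \ref{thm:loops}.

\begin{Lem}\label{lem:cells}
If a lattice $W$ has index $\kappa$ and $d(\Sigma)\le n$, then $\cH_{\kappa+n}\subset W\subset\cH_{\kappa-n}$.
\end{Lem}

\begin{proof}
Let $p_0=\min\Sigma$ and $q_0=\max(\Z\setminus\Sigma)$, so that $\cH_{q_0+1}\subset W\subset\cH_{p_0}$. There are $\dim\cH_{p_0}/W=\kappa-p_0$ integers $q>p_0$ outside $\Sigma$. Each pair $(p_0,q)$ is counted by $d(\Sigma)$, so $\kappa-p_0\le n$.

There are $\dim W/\cH_{q_0+1}=q_0+1-\kappa$ elements $p<q_0$ in $\Sigma$. For each, take the largest $\nu\ge0$ with $p-r\nu\in\Sigma$. The pair $(p-r\nu,q_0-r\nu)$ is counted by $d(\Sigma)$, and it determines $p$. So $q_0+1-\kappa\le n$.
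\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Let $\cP_x$ be the space of continuous paths $\gamma$ in $\mathrm U(E_x)$ from $\Id$ to $u(x)$ for which the loop $\det\gamma$ has degree zero. Locally on $X$ we can choose an orthonormal trivialization and write $u=e^{2\pi i\xi}$ with $\xi$ continuous and Hermitian. The formula
\begin{equation}\label{eq:triv}
\gamma(t)=e^{2\pi it\xi}\,\ell(e^{2\pi it})
\end{equation}
identifies $\cP_x$ with $\Omega_\kappa$, where $\kappa=-\tr\xi$ is a locally constant integer. So the $\cP_x$ form a fibre bundle $\cP\to X$. It has a section by hypothesis.

For $c>0$ let $\cP^c\subset\cP$ consist of the paths which are finite sums
\begin{equation}\label{eq:band}
\gamma(t)=\sum_{-c<\theta<c}e^{2\pi i\theta t}A_\theta,\qquad A_\theta\in\End(E_x),\quad u(x)A_\theta=e^{2\pi i\theta}A_\theta .
\end{equation}
These sets increase with $c$.

\smallskip
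\textit{Claim. Let $\Delta\subset X$ be a closed simplex and let $c>L-1/r$. Assume that $e^{\pm2\pi ic}$ are not eigenvalues of $u$ at any point of $\Delta$. Then over $\Delta$ the pair $(\cP,\cP^c)$ is isomorphic to $\Delta\times(\Omega_\kappa,\Omega')$ for a $2n$-connected pair $(\Omega_\kappa,\Omega')$.}
\smallskip

Choose $\xi$ over $\Delta$ with spectrum in $(-c,1-c)$. Write $c=c'+\nu_0$ with $c'\in(-c,1-c]$ and an integer $\nu_0\ge0$. Then $c'$ is never an eigenvalue of $\xi$. So the eigenvalues below $c'$ define a subbundle $E'$ over $\Delta$, of some rank $p$. Choose an orthonormal trivialization over $\Delta$ whose first $p$ vectors span $E'$.

Under \eqref{eq:triv}, the path $\gamma$ lies in $\cP^c$ exactly when $\ell=\sum\ell_\nu z^\nu$ is a Laurent polynomial and each $\ell_\nu$ maps into the sum of the eigenspaces of $\xi$ whose eigenvalues $\theta$ satisfy $|\theta+\nu|<c$. This inequality means that $0\le\nu<\nu_0$, or that $\nu=\nu_0$ and $\theta<c'$. So the condition is that the columns of $\ell$ lie in the span of $e_0,\dots,e_{d-1}$, where $d=r\nu_0+p$. It does not depend on $x\in\Delta$, and it defines a compact set $\Omega'\subset\Omega_\kappa^{\rm pol}$.

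Put $W=\ell\cH_0$. The columns of $\ell$ lie in $\cH_0$ if and only if $W\subset\cH_0$. The vectors $z^\nu\ell e_j$ ($\nu\in\Z$, $0\le j<r$) form an orthonormal basis of $\cH$, and $z\cH_d\subset\cH_d$. Hence the columns are orthogonal to $\cH_d$ if and only if $\cH_d\subset zW$. Therefore
\[\Omega'=\{W:\cH_{d-r}\subset W\subset\cH_0\}.\]
This is a closed union of cells, and so a subcomplex. Summing over the eigenvalues of $\xi$ with multiplicity, we have
\[\kappa=\sum_\theta(-\theta),\qquad d-r-\kappa=\sum_{\theta<c'}(\theta+\nu_0)+\sum_{\theta>c'}(\theta+\nu_0-1).\]
In both formulas each of the $r$ summands exceeds $c-1$, and $r(c-1)>n-1$. So $\kappa-n\ge0$ and $\kappa+n\le d-r$. By Lemma \ref{lem:cells}, $\Omega'$ contains all cells of real dimension at most $2n$. The Claim follows from Theorem \ref{thm:loops}.

Now fix $L-1/r<c_0<c_1<\dots<c_{2n+1}<L$. Triangulate $X$ so finely that, for every closed simplex $\Delta$ and every $j\le2n$, some $c\in(c_j,c_{j+1})$ satisfies the hypothesis of the Claim on $\Delta$. This is possible because $u(x)$ has finite spectrum, which varies continuously.

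Suppose that a section of $\cP$ has values in $\cP^{c_j}$ over the $(j-1)$-skeleton. By the Claim we can deform it over each $j$-simplex, relative to the boundary, into some $\cP^c$ with $\cP^{c_j}\subset\cP^c\subset\cP^{c_{j+1}}$. Since $\cP$ is a fibre bundle, this deformation extends from the $j$-skeleton to $X$. By induction on $j=0,\dots,2n$ we obtain a section $\gamma$ with values in $\cP^{c}$ for $c=c_{2n+1}<L$.

In \eqref{eq:triv}, $\det\ell$ is now a Laurent polynomial of modulus one on the circle, so it equals $z^\kappa$. Thus $\det\gamma=1$. Formula \eqref{eq:band} extends $\gamma$ to $\R$ with $\gamma(t+1)=u\gamma(t)$, so $\gamma(t)$ is unitary for all real $t$. Bernstein's inequality for bounded functions of exponential type, applied to $\langle\gamma(t)y,y'\rangle$, gives $\|\gamma'(t)\|\le2\pi c<2\pi L$. If $y$ is a unit vector and $|s-t|\le1/(4L)$, the spherical distance from $\gamma(s)y$ to $\gamma(t)y$ is therefore less than $\pi/2$. That is, $\operatorname{Re}\langle\gamma(s)^{-1}\gamma(t)y,y\rangle>0$.
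\end{proof}

\subsection{The Topological Solution}

For a vector $v$ let $v^*=\langle\cdot,v\rangle$.

\begin{Lem}\label{lem:accretive}
Over an open subset of $X$, let $v_1,\dots,v_s$ be sections spanning every fibre of $E$, let $\sigma=(\sum v_i\otimes v_i^*)^{1/2}$, and let $b$ be a continuous accretive automorphism. Then there are continuous $\alpha_i$ and $h_i$ such that $q_i=\Id+v_i\otimes\alpha_i$ satisfy
\[\sigma b\sigma^{-1}=q_1\cdots q_s,\qquad\det q_i=e^{h_i},\qquad\sum h_i=\tr\Log b .\]
Moreover $h_i=0$ where $v_i=0$, and all $\alpha_i$ and $h_i$ vanish where $b=\Id$.
\end{Lem}

\begin{proof}
Put $y_i=\sigma^{-1}v_i$ and $\Pi_i=\sum_{j\ge i}y_j\otimes y_j^*$. Then $\Id=\Pi_1\ge\Pi_2\ge\dots\ge\Pi_{s+1}=0$. Set
\[g_i=\sigma\big(\Id+\Pi_i(b-\Id)\big)\sigma^{-1}.\]
It has the same determinant as $\Id-\Pi_i+\Pi_i^{1/2}b\,\Pi_i^{1/2}$, which is accretive. So $g_i$ is invertible. We have $g_1=\sigma b\sigma^{-1}$, $g_{s+1}=\Id$, and
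\[q_i:=g_ig_{i+1}^{-1}=\Id+v_i\otimes y_i^*(b-\Id)\sigma^{-1}g_{i+1}^{-1}.\]
Apply the same formulas to $(1-t)\Id+tb$, and define $h_i$ by continuing the logarithm of $\det q_i$ from the value $0$ at $t=0$ to $t=1$. The remaining assertions follow from uniqueness of this continuation.
\end{proof}

Choose generators $f_{i1},\dots,f_{id}$ of $\fb_i$. Let $\widehat V_i$ be the list obtained from $V_i$ by replacing each entry $v$ with the string $f_{i1}v,\dots,f_{id}v$. Define $\widehat\Lambda_i$ likewise. These lists span the fibres over $X_i$. Hence the concatenated lists
\begin{equation}\label{eq:lists}
\widehat V_1,\widehat V_1,\widehat V_1,\widehat V_1,\ \dots,\ \widehat V_N,\widehat V_N,\widehat V_N,\widehat V_N\qquad\text{and}\qquad\widehat\Lambda_1,\dots,\widehat\Lambda_N
\end{equation}
span all fibres of $E$ and of $E^*$, respectively.

\begin{Prop}\label{prop:top}
A null-homotopic $F\in\SAut(E)$ has a continuous factorization along the lists \eqref{eq:lists}, with a system of logarithms.
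\end{Prop}

\begin{proof}
We take all $p_j=\Id$, with logarithm $0$. Let $F=Au$ be the polar decomposition, with $A$ positive and $u$ unitary. Both have determinant $1$. The polar decomposition of a null-homotopy of $F$ shows that Proposition \ref{prop:short} applies to $u$. Let $\gamma$ be the resulting homotopy, and put $F_t=A^t\gamma(t)$.

As in \cite[\S4.1]{IoK}, we cut this homotopy at times depending on $x$. Put $s_i=\chi_1+\dots+\chi_i$, with $\chi_i$ from Proposition \ref{prop:frames}. Then $F=g_1\cdots g_N$, where $g_i=F_{s_{i-1}}^{-1}F_{s_i}=b_i'b_i''$ and
\[b_i'=\gamma(s_{i-1})^{-1}A^{\chi_i}\gamma(s_{i-1}),\qquad b_i''=\gamma(s_{i-1})^{-1}\gamma(s_i).\]
Both are accretive, and both equal $\Id$ where $\chi_i=0$. Clearly $\tr\Log b_i'=0$. Also $\tr\Log b_i''=0$, because $\tr\Log(\gamma(s_{i-1})^{-1}\gamma(t))$ is continuous for $s_{i-1}\le t\le s_i$ and takes values in $2\pi i\Z$.

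Over $X_i$ let $\sigma_i$ be the positive automorphism attached to $\widehat V_i$ in Lemma \ref{lem:accretive}. Choose a real cutoff function $\psi_i$ supported in $X_i$ and equal to $1$ on $\operatorname{supp}\chi_i$. At each point either $\psi_i=1$ or $g_i=\Id$, so over $X_i$
\[g_i=\sigma_i\big(\sigma_i^{-\psi_i}\cdot b_i'\cdot b_i''\cdot\sigma_i^{\psi_i}\big)\sigma_i^{-1}.\]
Apply Lemma \ref{lem:accretive} to each of the four accretive automorphisms in the bracket. They equal $\Id$ outside $\operatorname{supp}\psi_i$, so the resulting covectors and logarithms extend by zero to $X$. This factors $g_i$ along four copies of $\widehat V_i$. The logarithms add up to zero, since the contributions of $\sigma_i^{\mp\psi_i}$ cancel.
\end{proof}

\subsection{Application of the Oka Principle}

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
Propositions \ref{prop:top} and \ref{prop:oka} give a holomorphic factorization \eqref{eq:fact} along the lists \eqref{eq:lists}, with a system of logarithms. These logarithms are holomorphic, being continuous logarithms of holomorphic functions. Put $P=p_l\cdots p_1$ and $Q=q_1\cdots q_s$.

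Consider a factor $\Id+fv\otimes\alpha$, where $v$ is an entry of $V_i$ and $f$ is one of the generators of $\fb_i$. Its logarithm $h$ vanishes on $\{f=0\}$. Near this set it therefore equals $\Log(1+f\alpha(v))$. So $h$ is locally divisible by $f$, and Theorem B gives $h\in fR\subset\fb_i$.

The product of the factors in one string $f_{i1}v,\dots,f_{id}v$ has the form $\Id+v\otimes\alpha$ with $\alpha\in\fb_i\Gamma(E^*)$. Hence the factors coming from one part of one copy of $V_i$ multiply to a block of type $i$. As its logarithm we take the sum of theirs. This gives the assertion on $Q$. The same argument applies to $P^T=p_1^T\cdots p_l^T$.
\end{proof}

\section{From Pseudo-Reflections to Unipotent Factors}\label{s:unipotent}

For $g\in\Aut(E)$ let $|g|\in\{0,1,\dots,\infty\}$ be the least number of unipotent holomorphic automorphisms with product $g$. It is invariant under inversion, conjugation and transposition. So $\dist(g,g')=|g^{-1}g'|$ is a distance, with infinite values allowed, which is invariant under left and right multiplication.

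For $v\in\Gamma(E)$ let $G(v)$ be the group of all automorphisms $\Id+v\otimes\alpha$ with $\alpha\in\Gamma(E^*)$. We have $gG(v)g^{-1}=G(gv)$. Since $\det(\Id+v\otimes\alpha)=1+\alpha(v)$, the elements of $G(v)$ of determinant $1$ are unipotent.

\subsection{Reduction of a Block}

We begin with two matrix identities. The first is the familiar formula for a product of reflections (compare \cite{Cox}), and the second is a form of the Whitehead lemma. The letters $U^+$ and $U^-$ denote upper and lower unitriangular matrices, and $\mathbf 1$ is the column $(1,\dots,1)^T$.

\begin{Lem}\label{lem:matrix}
Let $I\subset R$ be an ideal, possibly $R$ itself.
\begin{enumerate}
\item For $a=1,\dots,p$, let $C_a\in\operatorname{GL}_p(R)$ be congruent to $\Id$ modulo $I$ and differ from $\Id$ only in row $a$. Then $C_1\cdots C_p=U^+DU^-$ with $D$ diagonal.
\item If $D\in\operatorname{SL}_p(R)$ is diagonal and congruent to $\Id$ modulo $I$, then $D=U^+(\Id+\mathbf 1y)U^-$ for a row $y$ with $y\mathbf 1=0$.
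\end{enumerate}
In both cases the three factors are congruent to $\Id$ modulo $I$.
\end{Lem}

\begin{proof}
(1) Let $(t_{ab})_b$ be row $a$ of $C_a-\Id$. If $x'=C_1\cdots C_px$, then
\[x'_a-\sum_{b>a}t_{ab}x'_b=x_a+\sum_{b\le a}t_{ab}x_b .\]
So the product is the inverse of an upper unitriangular matrix times a lower triangular matrix. The diagonal entries $1+t_{aa}=\det C_a$ of the latter are units, and all $t_{ab}$ lie in $I$.

(2) Let $\delta_a=D_{aa}\cdots D_{pp}$ and $\delta_{p+1}=1$, and put $y_a=\delta_a-\delta_{a+1}\in I$. Then $y\mathbf 1=\delta_1-1=0$. The principal minor of $\Id+\mathbf 1y$ with indices $a,\dots,p$ is $1+y_a+\dots+y_p=\delta_a$, a unit. Gauss elimination from the lower right corner now gives $U^+(\Id+\mathbf 1y)U^-=D$. All multipliers used lie in $I$.
\end{proof}

\begin{Lem}\label{lem:three}
Let $W=(v_1,\dots,v_p)\in\Gamma(E)^p$ and $q_a=\Id+v_a\otimes\alpha_a\in G(v_a)$. If $\alpha_a(v_b)\in J(W)$ for all $a,b$ and $\det(q_1\cdots q_p)=1$, then $|q_1\cdots q_p|\le3$.
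\end{Lem}

\begin{proof}
View $W$ as a bundle map $X\times\C^p\to E$. For holomorphic bundle maps $A,B:E\to X\times\C^p$ put
\[g(A)=\Id+WA,\qquad C(A)=\Id+AW,\qquad A*B=A+B+AWB.\]
Both $g$ and $C$ turn $*$ into composition. Since $(WA)^{j+1}=W(AW)^jA$, the map $g(A)$ is unipotent whenever the matrix $C(A)$ is. By \eqref{eq:cramer}, every matrix congruent to $\Id$ modulo $J(W)$ has the form $C(A)$.

Let $A_a$ have $a$-th component $\alpha_a$ and all other components zero, and put $A=A_1*\dots*A_p$. Then $g(A)=q_1\cdots q_p$ and $\det C(A)=\det g(A)=1$. The two parts of Lemma \ref{lem:matrix} give $C(A)=U^+(\Id+\mathbf 1y)U^-$, with $y\mathbf 1=0$ and $U^\pm\equiv\Id$ modulo $J(W)$. Choose $B^\pm$ with $C(B^\pm)=(U^\pm)^{-1}$. Then $C(B^+*A*B^-)=\Id+\mathbf 1y$ is unipotent. So $g(B^+)$, $g(B^-)$ and $g(B^+)g(A)g(B^-)$ are all unipotent.
\end{proof}

\begin{Cor}\label{cor:block}
Let $q$ be a block along the part $(v_1,\dots,v_k)$, with logarithm $h$. Then there is $\rho\in G(v_1)$ with $\det\rho=e^h$ and $\dist(\rho,q)\le3$.
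\end{Cor}

\begin{proof}
If $q$ has type $i$, then $h\in\fb_i\subset J(v_1,\dots,v_k)$. By \eqref{eq:cramer} there is $\mu$ with $\mu(v_b)=h\delta_{1b}$. Put $\rho=\exp(v_1\otimes\mu)$. Absorb $\rho^{-1}$ into the first factor of $q$, and apply Lemma \ref{lem:three} to $\rho^{-1}q$.
\end{proof}

\subsection{Cancelling the Determinants}

A determinant can be moved from one pseudo-reflection to another at bounded cost, however far apart the two stand in the product.

\begin{Lem}\label{lem:transfer}
Let $\rho_1\cdots\rho_s$ be a product with $\rho_a\in G(w_a)$. Let $a\ne b$, $w'\in\Gamma(E)$ and $h\in J(w_a,w')^2J(w_b)$. Then $\rho_a$ and $\rho_b$ can be replaced by elements of $G(w_a)$ and $G(w_b)$ with determinants $e^h\det\rho_a$ and $e^{-h}\det\rho_b$, in such a way that the product moves by distance at most $10$.
\end{Lem}

\begin{proof}
We first note:
\begin{itemize}
\item[$(*)$] If $f\in J(v,w)$, there are $\tau\in G(v)$ and $\tau'\in G(w)$, both of determinant $e^f$, with $\dist(\tau,\tau')\le3$.
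\end{itemize}
Indeed, take $\mu_1,\mu_2$ as in \eqref{eq:cramer}, put $\tau=\exp(v\otimes\mu_1)$ and $\tau'=\exp(w\otimes\mu_2)$, and apply Lemma \ref{lem:three} to $\tau^{-1}\tau'$.

Next, for any three sections,
\begin{equation}\label{eq:pluecker}
J(v,v')J(w)\subset J(v,w)+J(v',w).
\end{equation}
To see this, expand, for a $1$-form $\beta$ and a $2$-form $\omega$,
\[(\beta\wedge\omega)(w,v,v')=\beta(w)\omega(v,v')+\beta(v)\omega(v',w)+\beta(v')\omega(w,v).\]
The left side and the last term lie in $J(v,w)$, and the middle term lies in $J(v',w)$.

Now let $h\in J(v,v')^2J(w)$. By \eqref{eq:pluecker}, $h=h_1+h_2$ with $h_1\in J(v,w)$ and $h_2\in J(v,v')J(v',w)$. Apply $(*)$ to $h_2$, once for $(v,v')$ and once for $(v',w)$. The two resulting elements of $G(v')$ have equal determinants, so their distance is at most $1$. This gives elements of $G(v)$ and $G(w)$ of determinant $e^{h_2}$ at distance at most $7$. Multiply them by the elements which $(*)$ provides for $h_1$. We get $\tau\in G(v)$ and $\tau'\in G(w)$ of determinant $e^h$ with $\dist(\tau,\tau')\le10$.

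Suppose $a<b$, and put $M=\rho_{a+1}\cdots\rho_{b-1}$. Use the previous paragraph with $v=w_a$, $v'=w'$ and $w=Mw_b$, noting that $J(w)=J(w_b)$. Replace $\rho_a$ by $\rho_a\tau$, and $\rho_b$ by $M^{-1}\tau'^{-1}M\rho_b\in G(w_b)$. The effect on the product is to insert $\tau\tau'^{-1}$ after $\rho_a$. If $a>b$, apply this to the inverse product and to $-h$.
\end{proof}

\begin{Prop}\label{prop:cancel}
Let $g$ be a product, in any order, of factors $\rho_{ia}\in G(w_{ia})$, $1\le i\le N$, $0\le a\le t$. Assume that $w_{i0}$ is the first entry of a part of $V_i$, and that $\det\rho_{ia}=e^{h_{i,a}}$ with
\[h_{i,a}\in\fb_i\cap\fa_i^2J(w_{ia}),\qquad\sum_{i,a}h_{i,a}=0 .\]
Then $|g|\le(11t+81)N$.
\end{Prop}

\begin{proof}
Let $w_i'$ be the second entry of the part which begins with $w_{i0}$; it exists because $k\ge2$. Then $\fa_i\subset J(w_{i0},w_i')\subset J(w_{i0})$. So $tN$ applications of Lemma \ref{lem:transfer} make $\det\rho_{ia}=1$ for $a\ge1$ and $\det\rho_{i0}=e^{h_i}$, where $h_i=\sum_ah_{i,a}\in\fb_i$.

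Take the functions $h_{ij}$ of Proposition \ref{prop:frames}(2). They lie in
\[\fa_i^3\fa_j^3\subset J(w_{i0},w_i')^2J(w_{j0}).\]
For each of the at most $8N$ edges $\{i,j\}$, use Lemma \ref{lem:transfer} to multiply $\det\rho_{i0}$ by $e^{-h_{ij}}$ and $\det\rho_{j0}$ by $e^{-h_{ji}}$. Now all $(t+1)N$ factors have determinant $1$, so they are unipotent. Hence $|g|\le10(t+8)N+(t+1)N$.
\end{proof}

The definitions of Section \ref{s:frames} are symmetric in $E$ and $E^*$. So Corollary \ref{cor:block} and Proposition \ref{prop:cancel} also hold in $\Aut(E^*)$, with $\Lambda_i$ in place of $V_i$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
A unipotent $u$ is joined to $\Id$ by the special automorphisms $\Id+t(u-\Id)$. So the condition is necessary.

Conversely, write $F=PQ$ as in Theorem \ref{thm:blocks}. Let $H$ be the sum of the logarithms of the dual blocks. Those of the blocks of $Q$ then add up to $-H$. We first pass this determinant from $P$ to $Q$.

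Choose $f_i\in\fb_i$ with $\sum f_i=1$, and then $c_i\in R$ with $\sum c_if_i^2=1$. Let $\lambda_i$ be the first entry of $\Lambda_i$. Since $\fb_i\subset J(\lambda_i)$, there is $y_i\in\Gamma(E)$ with $\lambda_i(y_i)=f_i$. Put
\[\beta_i=\exp(Hc_if_i\;y_i\otimes\lambda_i),\qquad B=\beta_1\cdots\beta_N .\]
Then $\beta_i\in G(y_i)$, $\beta_i^T\in G(\lambda_i)$ and $\det\beta_i=\exp(Hc_if_i^2)$. The exponents $Hc_if_i^2$ add up to $H$. Since $f_i$ lies in $\fb_i\subset\fa_i^2$, in $J(y_i)$ and in $J(\lambda_i)$, the $i$-th exponent lies in $\fb_i$, in $\fa_i^2J(y_i)$ and in $\fa_i^2J(\lambda_i)$.

In $BQ$, replace each of the $12N$ blocks by the pseudo-reflection from Corollary \ref{cor:block}. The logarithm of a block of type $i$ with first entry $v_1$ lies in $\fb_i\subset\fa_i^3\subset\fa_i^2J(v_1)$. So Proposition \ref{prop:cancel} applies to the new product with $t=12$, and
\[|BQ|\le36N+213N=249N .\]
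The same argument for $(PB^{-1})^T=(B^T)^{-1}P^T$, with $t=3$, gives
\[|PB^{-1}|\le9N+114N=123N .\]
Therefore $|F|\le372N=2976L\le3000L$.
\end{proof}

\section{The Number of Factors}\label{s:number}

The lower bound comes from an Euler class. Obstructions of this kind are familiar for homogeneous $C^*$-algebras; see for instance \cite[\S8]{ChR}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The upper bound is Theorem \ref{thm:main}. Let $X=(\C^*)^n$, and let $x_1,\dots,x_n$ be the standard basis of $H^1(X,\Z)$. As $X$ is Stein, there is a holomorphic line bundle $\mathcal L$ with $c_1(\mathcal L)=\sum_{j\le n/2}x_{2j-1}x_{2j}$. Then $c_1(\mathcal L)^{\lfloor n/2\rfloor}\ne0$. Let
\[E=\mathcal L\oplus(X\times\C^{r-1}),\qquad F=\operatorname{diag}(2,\tfrac12,1,\dots,1).\]
The path $\operatorname{diag}(2^t,2^{-t},1,\dots,1)$ shows that $F$ is null-homotopic.

Suppose $F=u_1\cdots u_K$ with all $u_j$ unipotent; clearly $K\ge2$. The components $\mathcal L\to X\times\C^{r-1}$ of $u_1,\dots,u_{K-1}$ form a section of $(\mathcal L^*)^{\oplus(K-1)(r-1)}$. At a zero $x$ of this section, $u_1,\dots,u_{K-1}$ and $F$ would preserve the line $\mathcal L_x$, and so would $u_K$. Being unipotent, all $u_j$ would act on it as the identity, whereas $F$ acts by $2$. So the section has no zeros, and $c_1(\mathcal L)^{(K-1)(r-1)}=0$. Hence $(K-1)(r-1)\ge\lfloor n/2\rfloor+1\ge(n+1)/2$.
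\end{proof}

For the trivial bundle the frames, the graph and the logarithms are not needed.

\begin{proof}[Proof of Theorem \ref{thm:trivial}]
By polar decomposition and Proposition \ref{prop:short}, the given map $F$ is a product of $4L+1$ continuous accretive maps: one positive and $4L$ unitary. Apply Lemma \ref{lem:accretive} to each of them with the standard basis, for which $\sigma=\Id$. Taking all $p_j=\Id$, we get a continuous factorization \eqref{eq:fact} along $4L+1$ copies of the standard basis and one copy of the dual basis. Proposition \ref{prop:oka} gives a holomorphic one.

By Lemma \ref{lem:matrix}(1) and its transpose, $F$ is then a product of $4L+2$ holomorphic matrices of the form $U^+DU^-$. Diagonal matrices normalize both unitriangular groups. So we may collect all diagonal factors in the last of these matrices, where their product has determinant $1$. By Lemma \ref{lem:matrix}(2) this last matrix has the form $U^+(\Id+\mathbf 1y)U^-$ with $y\mathbf 1=0$.

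Let $C$ be a constant lower unitriangular matrix with first column $\mathbf 1$. Then $C^{-1}(\Id+\mathbf 1y)C$ is upper unitriangular, so the last matrix is a product of four alternating unitriangular factors. The total is $2(4L+1)+4=8\lceil n/r\rceil+14$.
\end{proof}

There is a second way from trivial to arbitrary bundles, by the patching argument of Quillen \cite{Qui} and Suslin \cite{Sus}. It loses a factor $n+1$, but its constants are much smaller.

\begin{Prop}\label{prop:patch}
$K(n,r)\le(n+1)\big(8\lceil (n+1)/r\rceil+14\big)$.
\end{Prop}

\begin{proof}
Pull back the bundle of special automorphisms to $X\times\C$. It has the dominating spray $g\exp(\sum t_ja_j)$, where the sections $a_j$ span the trace zero endomorphisms. Theorem \ref{thm:oka}, with the subvariety $X\times\{0,1\}$, turns a null-homotopy of $F$ into a family $F_t\in\SAut(E)$ which is holomorphic in $(x,t)\in X\times\C$, with $F_0=\Id$ and $F_1=F$.

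The dimension count of Lemma \ref{lem:generic} gives $r$-tuples of sections $W_1,\dots,W_{n+1}$ such that at each point one of them is a basis. Choose $f_i\in J(W_i)$ and $c_i\in R$ with $\sum c_if_i^3=1$, and put $s_i=\sum_{j\le i}c_jf_j^3$. Then $F$ is the product of the $g_i=F_{s_{i-1}}^{-1}F_{s_i}$. It suffices to show that $|g_i|\le K:=8\lceil (n+1)/r\rceil+14$.

Fix $i$ and write $W,f,c$ for $W_i,f_i,c_i$. Cramer's rule gives $M:E\to X\times\C^r$ with $MW=f\,\Id$ and $WM=f\,\Id$. Write $F_{s_{i-1}}^{-1}F_{s_{i-1}+t}=\Id+tA(t)$, and set
\[C(t)=\Id+t\,MA(ft)W .\]
Then $\det C(t)=\det(\Id+ftA(ft))=1$ and $C(0)=\Id$. So $C$ is a null-homotopic holomorphic map $X\times\C\to\operatorname{SL}_r(\C)$. By Theorem \ref{thm:trivial}, $C=U_1\cdots U_K$ with unitriangular $U_j$.

With $B_j=U_1(0)\cdots U_{j-1}(0)$, the matrix $C(t)$ is also the product of the unipotent matrices
\[B_jU_j(t)U_j(0)^{-1}B_j^{-1}=\Id+tY_j(t),\]
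where $Y_j$ is holomorphic. Put $u_j=\Id+cf\,WY_j(cf^2)M$. Where $f=0$, we have $u_j=g_i=\Id$. Where $f\ne0$, the map $u_j=W(\Id+cf^2Y_j(cf^2))W^{-1}$ is unipotent, and
\[u_1\cdots u_K=W\,C(cf^2)\,W^{-1}=\Id+cf^3A(cf^3)=g_i .\qedhere\]
\end{proof}

\begin{Rem}
With the theorem of \cite{IKa} in place of Theorem \ref{thm:trivial}, the last proof gives the existence part of Theorem \ref{thm:main} independently of Sections \ref{s:pseudo} and \ref{s:unipotent}. We have not tried to optimize the constant $3000$, and we do not determine the exact value of $K(n,r)$. Our lower bound uses a nontrivial bundle, so it does not decide whether the dependence on $r$ in Theorem \ref{thm:trivial} is optimal. The lower bounds of \cite{Ph,HK} for trivial bundles have order $n/r^2$.
\end{Rem}

\end{document}
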